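\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\MD}{\textsf{MD}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Jirr}{J_{\mathrm{irr}}}
\newcommand{\git}{/\!\!/}
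\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Rf}{Ref}
\DeclareMathOperator{\WDiv}{WDiv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Mori dream stacks with arbitrary stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a normal algebraic stack with finite inertia is a Mori dream stack exactly when its coarse moduli space is a Mori dream space, with no condition on stabilisers, ramification or characteristic. In characteristic zero, every smooth separated Deligne-Mumford stack over a Mori dream variety has a quotient presentation over the spectrum of its Cox ring, once a factor $\SL_n$ is added to the group. For this we show that a smooth separated Deligne-Mumford stack whose coarse moduli space is a scheme is a quotient stack. Finally, for stabilisers of positive dimension the equivalence fails for good moduli spaces, and we construct the variety which takes their place.
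\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Mori dream spaces go back to Yi Hu and Se\'an Keel \cite{HK}. They are singled out by the finite generation of the Cox ring $\RR(X)$, from which they can be recovered as GIT quotients.

In \cite{HM1}, Andreas Hochenegger and Elena Martinengo carry this notion over to smooth separated Deligne-Mumford stacks in characteristic zero. Such a stack $\XX$ is an \emph{\MD-stack} if its invertible functions are constant and both $\Pic(\XX)$ and $\RR(\XX)$ are finitely generated. Their main theorem has two parts. The first says that the coarse moduli scheme $X$ of an \MD-stack is an \MD-space. It gives the converse under two hypotheses: the generic stabiliser is abelian, and the ramification divisor has simple normal crossings. The second part describes by root constructions the \emph{\MD-quotient stacks}, which are those of the form
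\[
\XX=[(\Spec\RR(\XX)\setminus V(\Jirr))/H_\XX],\qquad H_\XX=\Hom(\Pic(\XX),\kk^*).
\]
All other \MD-stacks, for instance those with a non-abelian stabiliser, are left without a quotient description.

The second part is extended to singular stacks in \cite[Thm.~4.3]{HM2} and, together with Fabio Tonini, in \cite{HMT}. Concerning the first part, Lukas Braun and Joaqu\'in Moraga show in \cite[Prop.~3.6]{BM} that the Cox ring of a complex log pair is finitely generated if and only if that of the underlying variety is. This amounts to the case of trivial generic stabiliser in characteristic zero.

In this article we remove both hypotheses from the first part, together with smoothness, separatedness and the restriction on the characteristic. We also give a quotient description for every \MD-stack in the setting of \cite{HM1}. See Definition~\ref{def:md} for the terminology in the singular case.

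\begin{maintheorem}[Theorems \ref{thm:equiv} and \ref{thm:presentation}]
Let $\XX$ be a normal algebraic stack with finite inertia over an algebraically closed field $\kk$, and let $X$ be its coarse moduli space.
\begin{enumerate}
\item $\XX$ is an \MD-stack if and only if $X$ is an \MD-space. In this case
\[
\RR(\XX)=\RR(X)[z_1,\dots,z_r]/(z_i^{l_i}-s_i\mid i=1,\dots,r),
\]
where the $s_i$ cut out the branch divisors and the $l_i$ are their multiplicities.
\item Suppose that $\kk$ has characteristic $0$, that $\XX$ is smooth and separated and that $X$ is a scheme. If $X$ is an \MD-space, then there is a normal affine variety $W$ with an action of $\SL_n\times H_\XX$, for some $n$, such that
\[
W\git\SL_n=\Spec\RR(\XX)\quad\text{and}\quad \XX=[(W\setminus V(\Jirr))/(\SL_n\times H_\XX)].
\]
\end{enumerate}
\end{maintheorem}

The \MD-quotient stacks are the case $n=1$. As \MD-spaces need not be quasi-projective, the difficulty in (2) is to see that $\XX$ is a quotient stack at all. This is known for trivial generic stabiliser, by Dan Edidin, Brendan Hassett, Andrew Kresch and Angelo Vistoli \cite{EHKV}; see also \cite{Totaro}. It is also known for quasi-projective $X$, by \cite{KV,Kresch} and Ofer Gabber's theorem on the Brauer group \cite{deJong}. We prove it without either assumption.

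\begin{theorem*}[Theorem \ref{thm:generating} and Corollary \ref{cor:brauer}]
In characteristic $0$, every smooth separated Deligne-Mumford stack whose coarse moduli space is a scheme is a quotient stack and has the resolution property. In particular, $\Br(X)=H^2_{\text{\rm\'et}}(X,\Gm)$ for every smooth variety $X$ over $\kk$.
\end{theorem*}

The last equality is a question of Grothendieck. As far as we know, it was open for smooth varieties which are not quasi-projective; see \cite{Mathur} for partial results.

One would like the first part of the Main Theorem to hold for good moduli spaces as well. It does not, but there is a replacement for all stacks.

\begin{theorem*}[Theorems \ref{thm:cox}, \ref{thm:down}, \ref{thm:equiv}, \ref{thm:counter} and \ref{thm:roots}]
Let $\XX$ be any normal algebraic stack.
\begin{enumerate}
\item The divisorial valuations of $\XX$ define a smooth quasi-projective variety $Y$, and $\XX$ is an \MD-stack if and only if $Y$ is an \MD-space. \MD-quotient stacks are described by generalised root constructions starting from $\RR(Y)$.
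\item A good or adequate moduli space of an \MD-stack is an \MD-space. The converse holds if $\XX$ is smooth and the stabiliser of each closed point has only finitely many characters.
\item Unless $\kk$ is algebraic over a finite field, every smooth projective variety of dimension at least $2$ is the good moduli space of a smooth stack which is not an \MD-stack. A single closed point with stabiliser $\Gm$ suffices.
\end{enumerate}
\end{theorem*}

Our presentation of the Cox ring and its proof follow the model of J\"urgen Hausen and Hendrik S\"u\ss\ \cite[Thm.~1.2]{HS}, who treat varieties with a torus action; see \cite{Vezier} for other groups. The passage to the moduli space extends Hendrik B\"aker's theorem on good quotients \cite{Baeker}.

\subsection*{Notation and Conventions}
The field $\kk$ is algebraically closed, of any characteristic unless stated otherwise. Stacks and algebraic spaces are understood as in \cite{LMB} and are of finite type over $\kk$. Apart from torsors and root constructions, they are normal and irreducible. They need not be separated, whereas varieties are. For a finitely generated abelian group $A$ we put $\mathsf D(A)=\Spec\kk[A]$.

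\section{Preliminaries}

\subsection{Mori dream stacks and Cox rings}

Let $\XX$ be a stack. Its function field $\kk(\XX)$ is the union of the rings $H^0(\UU,\OO)$ for non-empty open $\UU\subset\XX$. A prime divisor $\DD$ is an integral closed substack of codimension one. Its order function $\ord_\DD$ is computed on a smooth atlas, along any component of the preimage of $\DD$. By normality, a rational function without poles is regular. For a Weil divisor $\cA$ we write
\[
\Gamma(\cA)=\{f\in\kk(\XX)^*\mid \dv f+\cA\ge0\}\cup\{0\}.
\]
Let $\Rf(\XX)$ be the group of reflexive sheaves of rank one, that is, the Picard group of the smooth locus. The divisor class group $\Cl(\XX)$ is the subgroup of those sheaves which have a non-zero rational section. For an algebraic space the two groups agree.

\begin{lemma}\label{lem:gerbe}
A dense open substack of $\XX$ is a gerbe $p\colon\UU\to U$ over a smooth affine variety. We have $\kk(\XX)=\kk(U)$, and $p$ identifies the prime divisors of $\UU$ and $U$ together with their order functions. The group $\Rf(\XX)/\Cl(\XX)$ is finitely generated.
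\end{lemma}

\begin{proof}
The gerbe exists by \cite[Thm.~11.5]{LMB}, after shrinking the base. Locally in the fppf topology it is the classifying stack of a flat group. Hence $p$ is smooth, it is a homeomorphism, and $p_*\OO_\UU=\OO_U$. This gives the second sentence.

Let $G$ be the stabiliser of the geometric generic point. It is a group scheme of finite type over a field, so its character group is finitely generated. Every $L\in\Rf(\XX)$ defines a character of $G$. If this character is trivial, then $p_*(L|_\UU)\neq0$ by flat base change, so $L\in\Cl(\XX)$.
\end{proof}

Suppose that $H^0(\XX,\OO^*)=\kk^*$. As $\kk^*$ is divisible, we can choose a decomposition $\kk(\XX)^*=\kk^*\times\Phi$. We put
\[
\cS(\XX)=\bigoplus_{\cA\in\WDiv(\XX)}\Gamma(\cA)\,t^{\cA},\qquad
\RR(\XX)=\cS(\XX)/(f\,t^{-\dv f}-1\mid f\in\Phi).
\]
The \emph{Cox ring} $\RR(\XX)$ is graded by $\Rf(\XX)$. Its part of degree $[\cA]$ is $\Gamma(\cA)$, and it vanishes in degrees outside $\Cl(\XX)$. Up to isomorphism the multiplication is independent of all choices, again because $\kk^*$ is divisible; see \cite{HMT}. The class of $t^\DD$ is the \emph{canonical section} of a prime divisor $\DD$.

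\begin{definition}\label{def:md}
A stack $\XX$ is an \emph{\MD-stack} if $H^0(\XX,\OO^*)=\kk^*$, the group $\Rf(\XX)$ is finitely generated and the $\kk$-algebra $\RR(\XX)$ is finitely generated. An algebraic space with these properties is an \emph{\MD-space}. In either case we set
\[
H_\XX=\mathsf D(\Rf(\XX)),\qquad \cC(\XX)=[\Spec\RR(\XX)/H_\XX].
\]
\end{definition}

For smooth Deligne-Mumford stacks this is the definition of \cite{HM1}. There an \MD-space is also required to have quotient singularities, which is automatic for the coarse moduli space of such a stack.

\begin{lemma}\label{lem:multi}
For Weil divisors $\cA_1,\dots,\cA_s$ on an \MD-stack $\XX$, the algebra $\bigoplus_{a\in\ZZ^s}\Gamma(\sum a_i\cA_i)$ is finitely generated.
\end{lemma}

\begin{proof}
It is the ring of $H_\XX$-invariants of $\RR(\XX)[u_1^{\pm1},\dots,u_s^{\pm1}]$, where $\deg u_i=-[\cA_i]$.
\end{proof}

Let $\XX$ be an \MD-stack with $\Pic(\XX)=\Rf(\XX)$, for example a smooth one. The relative spectrum of $\bigoplus_{L\in\Pic(\XX)}L$ is an $H_\XX$-torsor $\widehat\XX\to\XX$ with ring of functions $\RR(\XX)$; see \cite{HM1,HMT}. Every line bundle on $\XX$ becomes trivial on $\widehat\XX$. We call $\XX$ an \emph{\MD-quotient stack} if the resulting morphism $c\colon\XX\to\cC(\XX)$ is an open immersion.

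If $\XX$ has finite inertia, we define $\Jirr\subset\RR(\XX)$ as in \cite{HM2}. It is generated by the homogeneous $f$ whose non-vanishing locus $\XX_f$ has an affine coarse moduli space.

\subsection{Moduli spaces}

A morphism $\pi\colon\XX\to X$ to an algebraic space is an \emph{adequate moduli space} if $\pi_*\OO_\XX=\OO_X$ and the following holds. For every surjection $\cA\to\cA'$ of quasi-coherent $\OO_\XX$-algebras, each section of $\pi_*\cA'$ over an affine scheme \'etale over $X$ has a power which lifts to $\pi_*\cA$. Good moduli spaces are adequate, and the two notions agree in characteristic $0$.

\begin{proposition}[{\cite[Main Thm., Prop.~8.2.1, Sec.~4 and 5]{Alper}, \cite{KM}}]\label{prop:adequate}
Let $\pi\colon\XX\to X$ be an adequate moduli space.
\begin{enumerate}
\item $X$ is normal and of finite type. The map $\pi$ is surjective and closed, it remains an adequate moduli space after flat base change, and disjoint closed subsets have disjoint images.
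\item If $X$ is affine and $\cY\to\XX$ is affine, then $\cY\to\Spec H^0(\cY,\OO)$ is an adequate moduli space. It is an isomorphism if $\cY$ is an algebraic space.
\end{enumerate}
A stack with finite inertia has a coarse moduli space. It is an adequate moduli space, and $\pi$ is a homeomorphism preserving dimensions.
\end{proposition}

\subsection{Root constructions}\label{sec:roots}

We say that a stack is \emph{obtained by roots} from another one if it results from finitely many base changes along morphisms of the following types:
\begin{enumerate}
\item[(a)] $[\AA^n/\Gm^n]\to[\AA^1/\Gm]$, given by a monomial $T^l=T_1^{l_1}\cdots T_n^{l_n}$ with $n\geq1$ and all $l_j>0$;
\item[(b)] $\BB\Gm\to\BB\Gm$, given by the $r$-th power for some $r>0$;
\item[(c)] $[\AA^1/\Gm]\to\Spec\kk$ and $\BB\Gm\to\Spec\kk$.
\end{enumerate}
Type (a) with $n=1$ and type (b) are the roots of divisors and line bundles used in \cite{HM1}. The remaining ones create stabilisers of positive dimension.

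Start from $[\Spec R/\mathsf D(A)]$ for an $A$-graded ring $R$. In each case the homomorphism of groups is faithfully flat, so the base change is computed by taking fibre products of the schemes and of the groups. Thus (a), along a homogeneous $s\in R$, replaces $(R,A)$ by
\[
\bigl(R[T_1,\dots,T_n]/(T^l-s),\ (A\oplus\ZZ^n)/\ZZ(\deg s,-l)\bigr).
\]
Type (b), along $\alpha\in A$, gives $(R,(A\oplus\ZZ)/\ZZ(\alpha,-r))$. Type (c) gives $(R[S],A\oplus\ZZ)$ or $(R,A\oplus\ZZ)$.

\section{Construction of divisorial models}

The Cox ring only depends on the function field and the order functions. In this section we realise these data, up to multiplicities, on a variety.

\begin{definition}
A prime divisor $\DD$ of $\XX$ is \emph{horizontal} if $\ord_\DD$ vanishes on $\kk(\XX)^*$. A \emph{divisorial model} of $\XX$ is an algebraic space $Y$ with $\kk(Y)=\kk(\XX)$, together with a surjection $q$ from the non-horizontal prime divisors of $\XX$ to the prime divisors of $Y$, such that $\ord_\DD=l_\DD\ord_{q(\DD)}$ for positive integers $l_\DD$.
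\end{definition}

\begin{proposition}\label{prop:model}
Let $\XX$ be a stack.
\begin{enumerate}
\item $\XX$ has a divisorial model which is a smooth quasi-projective variety. Any two divisorial models which are varieties are isomorphic in codimension one.
\item There are only finitely many horizontal divisors. For any divisorial model the fibres of $q$ are finite, and almost all consist of one divisor $\DD$ with $l_\DD=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K=\kk(\XX)$ have transcendence degree $n$. Take $\UU\to U$ as in Lemma~\ref{lem:gerbe}, and let $\Sigma$ be the finite set of prime divisors disjoint from $\UU$. It contains all horizontal ones.

(1) For a non-horizontal $\DD$ write $\ord_\DD=l_\DD v_\DD$, where the valuation $v_\DD\colon K^*\to\ZZ$ is surjective. Let $V\to\XX$ be a smooth morphism from a variety whose image meets $\DD$. Then $\ord_\DD$ is the restriction of a valuation of $\kk(V)$ whose residue field has transcendence degree $\dim V-1$. Elements of $\kk(V)$ whose residues are algebraically independent over the residue field of $v_\DD$ are algebraically independent over $K$. So there are at most $\dim V-n$ of them, and the residue field of $v_\DD$ has transcendence degree at least $n-1$.

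For each non-horizontal $\DD\in\Sigma$, choose $n-1$ elements of $K$ with algebraically independent residues. Let $\overline Y$ be a normal projective variety with function field $K$, which dominates a projective closure of $U$ and on which all chosen elements are morphisms to $\mathbb P^1$. The centre on $\overline Y$ of every $v_\DD$, for $\DD$ in $\Sigma$ or not, has dimension at least $n-1$. It is therefore a prime divisor $q(\DD)$ with order function $v_\DD$. As $\overline Y$ is birational to $U$, almost all prime divisors of $\overline Y$ arise in this way. We obtain $Y$ by removing the others and the singular locus. Two divisorial models which are varieties have the same local rings in codimension one inside $K$, which gives the uniqueness.

(2) If $\ord_D(f)\ne0$, then every member of $q^{-1}(D)$ occurs in $\dv f$, so the fibres are finite. Shrink $U$ until it is also open in $Y$. Almost all prime divisors $D$ of $Y$ meet $U$ and are not the image of a member of $\Sigma$. For such a $D$, any $\DD\in q^{-1}(D)$ corresponds to a prime divisor $D'$ of $U$ with $\ord_{D'}=l_\DD\ord_D$. As $U$ is separated, $D'=D\cap U$ and $l_\DD=1$.
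\end{proof}

Fix a divisorial model $Y$. Let $\cZ_1,\dots,\cZ_m$ be the horizontal divisors, and let $D_1,\dots,D_r$ be the prime divisors of $Y$ whose fibre is not a single divisor with $l_\DD=1$. Write $q^{-1}(D_i)=\{\DD_{i1},\dots,\DD_{in_i}\}$ and $l_{ij}=l_{\DD_{ij}}$.

\begin{theorem}\label{thm:cox}
The stack $\XX$ is an \MD-stack if and only if $Y$ is an \MD-space. In this case
\[
\RR(\XX)=\RR(Y)[T_{ij},S_1,\dots,S_m]\big/\bigl(T_{i1}^{l_{i1}}\cdots T_{in_i}^{l_{in_i}}-s_i\mid i=1,\dots,r\bigr),
\]
where $T_{ij}$, $S_h$ and $s_i$ are the canonical sections of $\DD_{ij}$, $\cZ_h$ and $D_i$. Moreover,
\[
\Cl(\XX)=\Bigl(\Cl(Y)\oplus\bigoplus\ZZ\DD_{ij}\oplus\bigoplus\ZZ\cZ_h\Bigr)\Big/\Bigl\langle [D_i]-\sum_jl_{ij}\DD_{ij}\Bigr\rangle .
\]
\end{theorem}

\begin{proof}
Define an injection $q^*\colon\WDiv(Y)\to\WDiv(\XX)$ by $q^*D=\sum_{q(\DD)=D}l_\DD\DD$ on prime divisors. Then $\dv_\XX f=q^*\dv_Yf$ for every $f\in\kk(\XX)^*$. Hence $\XX$ and $Y$ have the same invertible functions, the formula for $\Cl(\XX)$ holds, and $\Cl(Y)$ is a subgroup of $\Cl(\XX)$ with finitely generated quotient. By Lemma~\ref{lem:gerbe}, $\Rf(\XX)$ is finitely generated if and only if $\Cl(Y)$ is. So we may assume that the first two conditions of Definition~\ref{def:md} hold on both sides.

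Every divisor on $\XX$ can be written in exactly one way as
\[
\cA=q^*D+\sum a_{ij}\DD_{ij}+\sum b_h\cZ_h\qquad\text{with } 0\le\min_j\frac{a_{ij}}{l_{ij}}<1\text{ for all }i .
\]
It is effective if and only if $D$ is effective and all $b_h\ge0$. Adding $\dv f$ to $\cA$ only changes $D$. Therefore $\Gamma(\cA)=\Gamma(D)$ if all $b_h\ge0$, and $\Gamma(\cA)=0$ otherwise.

This says that $\cS(\XX)$ is a free $\cS(Y)$-module. A basis consists of the monomials in $T_{ij}=t^{\DD_{ij}}$ and $S_h=t^{\cZ_h}$ which are divisible by none of the $\prod_jT_{ij}^{l_{ij}}$. The same monomials generate the $\cS(Y)$-module
\[
\cS(Y)[T_{ij},S_h]\big/\bigl(\textstyle\prod_jT_{ij}^{l_{ij}}-t^{D_i}\bigr),
\]
so the natural map from this algebra to $\cS(\XX)$ is an isomorphism. Using the same $\Phi$ for $\XX$ and $Y$, we obtain the formula for $\RR(\XX)$.

In particular $\RR(\XX)$ is finitely generated if $\RR(Y)$ is. Conversely, $\RR(Y)$ is the sum of the parts of $\RR(\XX)$ with degree in $\Cl(Y)$. So it is the ring of invariants of the diagonalisable group $\mathsf D(\Rf(\XX)/\Cl(Y))$, and it is finitely generated if $\RR(\XX)$ is.
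\end{proof}

\section{Characterisation of Mori dream stacks}

We now compare a stack with an adequate moduli space $\pi\colon\XX\to X$. Let $X^\circ$ be the smooth locus of $X$ and $\XX^\circ=\pi^{-1}(X^\circ)$. For a divisor $D$ on $X$, let $\pi^*D$ be the closure of the pullback of $D|_{X^\circ}$. One implication always holds.

\begin{theorem}\label{thm:down}
If $\XX$ is an \MD-stack, then $X$ is an \MD-space.
\end{theorem}

\begin{proof}
Since $\pi_*\OO_\XX=\OO_X$, the invertible functions agree. By the projection formula, $\Cl(X)=\Pic(X^\circ)$ embeds into $\Cl(\XX^\circ)$, which is a quotient of $\Cl(\XX)$. So $\Cl(X)$ is generated by finitely many divisors $D_1,\dots,D_s$.

Let $\cZ$ be the sum of the prime divisors disjoint from $\XX^\circ$. The projection formula also gives $\Gamma(D)=\bigcup_{b\in\ZZ}\Gamma(\pi^*D+b\cZ)$ for every $D$. We get surjections of algebras
\[
\bigoplus_{(a,b)\in\ZZ^{s+1}}\Gamma\Bigl(\sum a_i\pi^*D_i+b\cZ\Bigr)\longrightarrow\bigoplus_{a\in\ZZ^s}\Gamma\Bigl(\sum a_iD_i\Bigr)\longrightarrow\RR(X),
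\]
and the first algebra is finitely generated by Lemma~\ref{lem:multi}.
\end{proof}

\begin{lemma}\label{lem:criterion}
Suppose that $\kk(X)=\kk(\XX)$ and that the image of every prime divisor of $\XX$ has codimension at most one. Then $X$ is a divisorial model with $q(\DD)=\pi(\DD)$.
\end{lemma}

\begin{proof}
Every prime divisor meets $\XX^\circ$, so $\dv_\XX f=\pi^*\dv_Xf$. Hence a prime divisor $\DD$ dominating $X$ is horizontal. Otherwise $\ord_\DD=l_\DD\ord_{\pi(\DD)}$, where $l_\DD>0$ is the multiplicity of $\DD$ in $\pi^*(\pi(\DD))$. For a prime divisor $D$ of $X$ we have $\pi^*D\ne0$, as $\pi$ is surjective. Its components map onto $D$, so $q$ is surjective.
\end{proof}

\begin{theorem}\label{thm:equiv}
Assume one of the following:
\begin{enumerate}
\item $\XX$ has finite inertia and $X$ is its coarse moduli space;
\item $\XX$ is smooth and the stabiliser of every closed point has a finite character group.
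\end{enumerate}
Then $\XX$ is an \MD-stack if and only if $X$ is an \MD-space. In this case
\[
\RR(\XX)=\RR(X)[z_1,\dots,z_r]/(z_i^{l_i}-s_i\mid i=1,\dots,r),
\]
where the $s_i$ are the canonical sections of those prime divisors $D_i$ for which $\pi^*D_i$ has multiplicity $l_i>1$.
\end{theorem}

\begin{proof}
We claim that $\pi(\DD)$ is a prime divisor with preimage $\DD$, as a set, for every prime divisor $\DD$ of $\XX$. Granting this, any rational function on $\XX$ is regular on the preimage of a dense open subset of $X$, so $\kk(\XX)=\kk(X)$. By Lemma~\ref{lem:criterion}, $X$ is a divisorial model. Moreover $q$ is bijective and no divisor is horizontal, so Theorem~\ref{thm:cox} gives the result.

In case (1) the claim holds because $\pi$ is a homeomorphism preserving dimensions.

In case (2), let $s$ be the canonical section of the line bundle $L=\OO(\DD)$. Let $(V,v)$ be an affine \'etale neighbourhood of a closed point of $X$, and let $x$ be a closed point of $\XX_V=\XX\times_XV$ over $v$. By assumption a power of $L$ is trivial on the closed substack $\BB G_x$. Apply the definition of an adequate moduli space to
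\[
\bigoplus_{j\ge0}L^j\longrightarrow\bigoplus_{j\ge0}L^j|_{\BB G_x}.
\]
We obtain a section $u$ of some $L^N$ over $\XX_V$, with $N>0$, which does not vanish at $x$. By Proposition~\ref{prop:adequate}(1), it vanishes nowhere after shrinking $V$ around $v$. Then $s^N/u$ is a function on $V$ whose pullback cuts out $\DD$. This proves the claim.
\end{proof}

The condition on the stabilisers in (2) cannot be dropped. The stack in the next proof comes from a cobordant blow-up in the sense of \cite{Wlodarczyk}. The use of a non-torsion divisor of degree zero goes back to Zariski.

\begin{theorem}\label{thm:counter}
Suppose that $\kk$ is not algebraic over a finite field. Let $X$ be a smooth projective variety of dimension $n\ge2$. Then there are a point $p\in X$ and a good moduli space $\pi\colon\XX\to X$ such that $\XX$ is smooth, $\pi$ is an isomorphism over $X\setminus\{p\}$, the closed point over $p$ has stabiliser $\Gm$, and $\XX$ is not an \MD-stack.
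\end{theorem}

\begin{proof}
Choose a very ample divisor $A$ such that $n-1$ general members $A_i$ of $|A|$ intersect transversally in a connected curve $C$ of positive genus. Put $e=\deg A|_C$. There is a point $p\in C$ such that $A|_C-ep$ is not torsion. Otherwise every $\kk$-point of the Jacobian would be torsion, contrary to \cite[Thm.~10.1]{FJ}. We may assume $p\notin A$.

Take coordinates $x_1,\dots,x_n$ at $p$ such that $x_i$ defines $A_i$ for $i<n$, and give them the weights $e,\dots,e,1$. For $a\in\ZZ$ let $I_a\subset\OO_X$ be the ideal of functions of weighted order at least $a$ at $p$. Set
\[
\XX=\Bigl[\Spec_X\bigoplus_{a\in\ZZ}I_au^{-a}\Big/\Gm\Bigr].
\]
Its good moduli space is $X$, and $\pi$ is an isomorphism away from $p$. Near $p$ the relative spectrum is an \'etale base change of
\[
\AA^{n+1}\to\AA^n,\qquad (u,y)\mapsto(u^ey_1,\dots,u^ey_{n-1},uy_n).
\]
So $\XX$ is smooth, and the closed point over $p$ is the fixed point $u=y=0$. The only prime divisor over $p$ is $\cZ=\{u=0\}$, and $\ord_\cZ$ is the weighted order.

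Suppose that $\XX$ is an \MD-stack. By Lemma~\ref{lem:multi}, the algebra with homogeneous parts
\[
B_{m,a}=\Gamma(m\pi^*A-a\cZ)=H^0(X,I_a(mA))
\]
has finitely many homogeneous generators. Consider a section in $B_{m,a}$ with non-zero restriction to $C$. This restriction has degree $em$ and vanishes at $p$ to order at least $a$. By the choice of $p$, either $m>0$ and $a<em$, or $m=0$ and $a\le0$. Hence there is a $\delta<1$ such that $a\le\delta em$ for all generators with non-zero restriction to $C$. The same inequality then holds for all homogeneous elements with non-zero restriction to $C$.

Let $\mu\colon\widetilde X\to X$ be the blow-up of $I_e=(x_1,\dots,x_{n-1},x_n^e)$, with exceptional Cartier divisor $E$. The $A_i$ define sections of $\mu^*A-E$. Their common zero set is the strict transform of $C$, on which this divisor has degree $0$. So $\mu^*A-E$ is nef. As $\mu^*A-\lambda E$ is ample for small $\lambda>0$, it is ample for all rational $0<\lambda<1$. For sufficiently divisible $m$, the sections of $m(\mu^*A-\lambda E)$ form the space
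\[
H^0(X,I_e^{\lambda m}(mA))\subset B_{m,\lambda em},
\]
and they do not all vanish on $C$. Taking $\lambda>\delta$ gives a contradiction.
\end{proof}

\section{Construction of generating sheaves}\label{sec:generating}

In this section $\kk$ has characteristic $0$, and $\XX$ is a smooth separated Deligne-Mumford stack of dimension $d$. We assume that its coarse moduli space $\pi\colon\XX\to X$ is a scheme, hence a variety. No condition on the Cox ring is imposed.

The fibre $\EE_x$ of a coherent sheaf at a closed point is a representation of the stabiliser $G_x$. Following \cite{OS}, a vector bundle $\GG$ is a \emph{generating sheaf} if every $\GG_x$ contains all irreducible representations of $G_x$. Its dual is then generating, too.

\begin{theorem}\label{thm:generating}
The stack $\XX$ has a generating sheaf.
\end{theorem}

As in Gabber's theorem \cite{deJong}, we enlarge step by step the open set over which such a sheaf exists. Lemma~\ref{lem:stable} is a version for vector bundles of the extension of perfect complexes in \cite{TT}, and it leaves a superfluous direct summand. With an ample line bundle one could cancel this summand by a general homomorphism. Instead we make it small compared with the rank, in Lemma~\ref{lem:dilute}, and then absorb it in an extension.

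\subsection{Vector bundles and twists}

By $\EE^a$ we denote the direct sum of $a$ copies of a vector bundle $\EE$, whereas $L^{\otimes n}$ is a tensor power. A \emph{twist} of $\EE$ is its tensor product with a line bundle from $X$; this does not change the representations $\EE_x$. We write $\FF\le\EE$ if $\FF_x$ is isomorphic to a subrepresentation of $\EE_x$ for all closed points $x$. An \emph{embedding} of vector bundles is a homomorphism which is injective on all fibres, so that its cokernel is a vector bundle.

We use four facts.
\begin{enumerate}
\item[(F1)] Every non-empty affine open subset of $X$ is the non-vanishing locus $X_f$ of a section $f$ of a line bundle $L$ on $X$. Indeed, its complement has pure codimension one as $X$ is separated, and $X$ is $\QQ$-factorial.
\item[(F2)] Let $U\subset X$ be open, $\UU=\pi^{-1}(U)$ and $\UU_f=\pi^{-1}(U\cap X_f)$. For a quasi-coherent sheaf $\FF$ on $\UU$,
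\[
H^i(\UU_f,\FF)=\varinjlim_n H^i(\UU,\FF\otimes L^{\otimes n}),
\]
with transition maps given by $f$. Since $\pi_*$ is exact, this follows from the same statement for schemes.
\item[(F3)] Over an affine open subset of $X$, taking global sections is exact. So there every short exact sequence of vector bundles splits. Also, for a vector bundle $\FF$ and a coherent sheaf $\EE$, any equivariant maps $\FF_x\to\EE_x$ at finitely many closed points come from one homomorphism $\FF\to\EE$.
\item[(F4)] Over an affine open subset of $X$ there is a generating sheaf. Indeed, a smooth separated Deligne-Mumford stack in characteristic $0$ with quasi-projective coarse moduli space is a quotient stack \cite[Thm.~4.4]{Kresch}. So it has a vector bundle $\FF$ on which all stabilisers act faithfully, and $\bigoplus_{i\le N}\FF^{\otimes i}$ is generating for large $N$.
\end{enumerate}

\begin{lemma}\label{lem:twists}
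Let $U\subset X$ be a non-empty open subset and $\UU=\pi^{-1}(U)$.
\begin{enumerate}
\item Let $\GG$ be a generating sheaf on $\UU$. Then every coherent sheaf on $\UU$ is a quotient of a finite sum of twists of $\GG$. If $U$ is affine, then no twists are needed, and every vector bundle embeds into some $\GG^c$.
\item There is an integer $M\ge1$, depending only on $U$, with the following property. Whenever $\FF\le\EE$ are vector bundles on $\UU$, the bundle $\FF$ embeds into a sum of $M$ twists of $\EE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $U$ by affine open subsets $X_{g_1},\dots,X_{g_m}$. By (F2), a homomorphism defined over $X_{g_j}$ extends to $\UU$ after twisting and multiplying by a power of $g_j$.

(1) In the affine case, (F3) and Nakayama's lemma show that the images of homomorphisms from $\GG$ generate any coherent sheaf. Dualising this statement for $\GG^\vee$ gives the embeddings. In general we extend the surjections obtained over the $X_{g_j}$ and take their sum.

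(2) We work over $X_{g_j}$. Given a non-empty closed subset, pick a closed point on each irreducible component. By (F3), some homomorphism $\FF\to\EE$ is injective on the fibres at these points. Its degeneracy locus meets the given subset in smaller dimension. So there are $d+1$ homomorphisms whose degeneracy loci have no common point. We extend them to $\UU$ for all $j$ and take $M=m(d+1)$.
\end{proof}

\subsection{Extendable bundles}

Fix a non-empty open subset $U\subset X$, a generating sheaf $\GG$ on $\UU=\pi^{-1}(U)$ and a point $\xi\in X\setminus U$. We say that something is defined or holds \emph{near $\xi$} if it does so on $\pi^{-1}(U\cap U')$ for some open neighbourhood $U'$ of $\xi$. By (F1) this open substack can be taken of the form $\UU_f$ with $X_f$ affine. We write $\sim$ for isomorphism near $\xi$. Note that every twist of $\EE$ is isomorphic to $\EE$ near $\xi$.

A vector bundle $\NN$ defined near $\xi$ is \emph{extendable} if $\NN\sim\EE$ for a vector bundle $\EE$ on all of $\UU$.

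\begin{lemma}\label{lem:extension}
Let $\EE'$ and $\EE''$ be vector bundles on $\UU$, and let $0\to\EE'\to\NN\to\EE''\to0$ be exact near $\xi$. Then $\NN\sim\EE$, where $\EE$ is an extension on $\UU$ of $\EE''$ by a twist of $\EE'$.
\end{lemma}

\begin{proof}
Apply (F2) to the extension class in $H^1(\UU_f,\EE''^{\vee}\otimes\EE')$.
\end{proof}

\begin{lemma}\label{lem:stable}
For every vector bundle $\NN$ defined near $\xi$, some $\NN\oplus\GG^a$ is extendable.
\end{lemma}

\begin{proof}
Extend $\NN$ to a coherent sheaf on $\UU$, and resolve it by finite sums of twists of $\GG$ using Lemma~\ref{lem:twists}(1). As $\XX$ is smooth, the $d$-th syzygy is a vector bundle on $\UU$. Near $\xi$ we thus have exact sequences of vector bundles
\[
0\to\NN_{i+1}\to\GG^{b_i}\to\NN_i\to0\qquad(0\le i<d),
\]
where $\NN_0=\NN$ and $\NN_d$ is extendable. We prove the assertion for $\NN_i$ by descending induction.

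Suppose that $\NN_{i+1}\oplus\GG^a\sim\EE$ for a vector bundle $\EE$ on $\UU$. Adding $\GG^a$ to the first two terms gives an exact sequence
\[
0\to\EE\xrightarrow{\ \phi\ }\GG^b\to\NN_i\to0
\]
on some $\UU_f$, where $X_f$ is an affine neighbourhood of $\xi$. After twisting $\EE$ we may assume by (F2) that $\phi$ is defined on $\UU$, although it need not be an embedding there.

Cover $U$ by affine open subsets $X_{g_j}$, where $g_j$ is a section of $L_j$. Over $X_{g_j}$ choose an embedding $\psi_j\colon\EE\to\GG^c$. Over the affine set $X_{g_j}\cap X_f$ the map $\phi$ splits by (F3). So there $\psi_j=\theta_j\phi$ for some $\theta_j\colon\GG^b\to\GG^c$. For large $n$, the map $g_j^n\psi_j$ extends to $\UU$ and $g_j^n\theta_j$ extends to $\UU_f$. Put $\FF=\bigoplus_j\GG^c\otimes L_j^{\otimes n}$. We obtain an embedding $\psi\colon\EE\to\FF$ on $\UU$ and a map $\theta\colon\GG^b\to\FF$ on $\UU_f$. The equality $\psi=\theta\phi$ holds on a dense open substack, hence on $\UU_f$.

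The cokernel of the embedding $(\phi,\psi)\colon\EE\to\GG^b\oplus\FF$ is a vector bundle on $\UU$. On $\UU_f$, the automorphism $(v,w)\mapsto(v,w-\theta v)$ turns $(\phi,\psi)$ into $(\phi,0)$. So there the cokernel is $\NN_i\oplus\FF$, and $\FF$ is a sum of copies of $\GG$ near $\xi$.
\end{proof}

The superfluous summand can be made arbitrarily small compared with the rest.

\begin{lemma}\label{lem:dilute}
Let $\EE$ be a vector bundle on $\UU$ with $\EE\sim\NN\oplus\GG^a$ and $\GG^a\le\EE$. Then for every $c\ge0$ there are integers $s>ct$ and $t\ge0$ such that $\NN^s\oplus\GG^t$ is extendable.
\end{lemma}

\begin{proof}
Let $M$ be as in Lemma~\ref{lem:twists}(2). Suppose more generally that
\[
\EE\sim\NN^s\oplus\GG^t\qquad\text{and}\qquad\GG^t\le\EE .
\]
By (F2), the inclusion of the summand $\GG^t$ extends to a homomorphism $\iota\colon\GG^t\to\EE_0$ on $\UU$, where $\EE_0$ is a twist of $\EE$. There is also an embedding $\psi\colon\GG^t\to\EE_1\oplus\dots\oplus\EE_M$ into a sum of twists of $\EE$. Let $\EE'$ be the cokernel of the embedding
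\[
(\iota,\psi)\colon\GG^t\longrightarrow\EE_0\oplus\EE_1\oplus\dots\oplus\EE_M .
\]
Near $\xi$, the map $\iota$ is an isomorphism onto a direct summand with complement $\NN^s$. Hence
\[
\EE'\sim\NN^s\oplus\EE^M\sim\NN^{(M+1)s}\oplus\GG^{Mt}.
\]
At every closed point of $\UU$ we have $\EE'_x\oplus\GG_x^t\cong\EE_x^{M+1}$, and this contains $\GG_x^{(M+1)t}$. So $\GG^{Mt}\le\EE'$, and we can repeat the construction with the same $M$.

Starting from $(s,t)=(1,a)$, after $e$ steps we reach $(s,t)=((M+1)^e,M^ea)$. For large $e$ we have $s>ct$.
\end{proof}

The hypothesis $\GG^a\le\EE$ is achieved by tensoring with one fixed bundle, modelled on the Steinberg representation.

\begin{lemma}\label{lem:positive}
There is a vector bundle $\cP$ on $\XX$ with $\OO\le\cP$ and the following property. If $\FF$ and $\EE$ are vector bundles on $\UU$, and $\FF$ is a direct summand of $\EE$ on a dense open substack, then $\FF\otimes\cP\le\EE\otimes\cP$ on $\UU$.
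\end{lemma}

\begin{proof}
Let $N$ be a common multiple of the orders of all stabilisers. Let $\cP$ be the Schur functor for the partition $(N-1)\cdot(d,d-1,\dots,0)$, applied to $\OO\oplus T_\XX$. For a closed point $x$ let $G_x^0$ be the kernel of the action of $G_x$ on the tangent space. Suppose that $g\in G_x$ has eigenvalues $\zeta_0=1,\zeta_1,\dots,\zeta_d$ on $(\OO\oplus T_\XX)_x$. By the Weyl character formula, which here is a quotient of two Vandermonde determinants, its trace on $\cP_x$ is
\[
\prod_{i<j}\bigl(\zeta_i^{N-1}+\zeta_i^{N-2}\zeta_j+\dots+\zeta_j^{N-1}\bigr).
\]
If $g\notin G_x^0$, then some $\zeta_j$ is a non-trivial $N$-th root of unity, and the factor with index $(0,j)$ vanishes. Since $G_x^0$ acts trivially, $\cP_x$ is a positive multiple of the regular representation of $G_x/G_x^0$. In particular $\OO\le\cP$.

Tensoring a representation with $\kk[G_x/G^0_x]$ amounts to restricting it to $G_x^0$ and inducing it back. So it is enough to show that $\FF_x$ is contained in $\EE_x$ as a representation of $G_x^0$. There is an \'etale morphism $[Z/G_x]\to\UU$, where $Z$ is a smooth variety with a fixed point over $x$; see \cite[Lem.~2.2.3]{AV} and its proof. The group $G_x^0$ acts trivially on the tangent space at this point, hence on $Z$. The pullbacks of $\FF$ and $\EE$ to $Z$ therefore split into $G_x^0$-isotypic subbundles of constant ranks. The required inequalities between these ranks hold on a dense open subset of $Z$, hence everywhere.
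\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generating}]
Let $U\subset X$ be maximal among the open subsets over which a generating sheaf $\GG$ exists. It is non-empty by (F4). Suppose that there is a point $\xi\notin U$. By (F4), there is a generating sheaf $\VV$ over an affine neighbourhood $U'$ of $\xi$.

Restrict $\GG$ and $\GG^\vee$ to $\pi^{-1}(U\cap U')$ and extend them to coherent sheaves on $\pi^{-1}(U')$. By Lemma~\ref{lem:twists}(1), these are quotients of sums of copies of $\VV$ and $\VV^\vee$, respectively. So near $\xi$ there are exact sequences of vector bundles
\begin{equation}\label{eq:two}
0\to\GG\to\VV^p\to\cQ\to0,\qquad 0\to\KK\to\VV^q\to\GG\to0 .
\end{equation}
By Lemma~\ref{lem:stable}, there are vector bundles $\EE$ and $\FF$ on $\UU$ with
\begin{equation}\label{eq:stable}
\EE\sim\cQ\oplus\GG^a,\qquad\FF\sim\KK\oplus\GG^c .
\end{equation}
Replace $\GG,\VV,\cQ,\KK,\EE,\FF$ by their tensor products with the bundle $\cP$ of Lemma~\ref{lem:positive}. Then \eqref{eq:two} and \eqref{eq:stable} remain valid, $\GG$ and $\VV$ remain generating, and now $\GG^a\le\EE$. By Lemma~\ref{lem:dilute}, $\cQ^s\oplus\GG^t$ is extendable for some $s>ct$.

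Add $s$ copies of the first sequence in \eqref{eq:two} and $t$ copies of the second. This gives an exact sequence near $\xi$:
\[
0\to\GG^s\oplus\KK^t\to\VV^{ps+qt}\to\cQ^s\oplus\GG^t\to0 .
\]
The right term is extendable. So is the left one, because
\[
\GG^s\oplus\KK^t\sim\GG^{s-ct}\oplus\FF^t .
\]
By Lemma~\ref{lem:extension}, there is a vector bundle $\GG'$ on $\UU$ with $\GG'\sim\VV^{ps+qt}$. A twist of $\GG^{s-ct}$ embeds into it, so $\GG'$ is generating. After shrinking $U'$ we can glue $\GG'$ and $\VV^{ps+qt}$ to a generating sheaf over $U\cup U'$. This contradicts the maximality of $U$.
\end{proof}

\begin{corollary}\label{cor:brauer}
The stack $\XX$ is the quotient of an algebraic space by some $\GL_n$, and every coherent sheaf on it is a quotient of a vector bundle. For every smooth variety $X$ over $\kk$, each class in $H^2_{\text{\rm\'et}}(X,\Gm)$ is represented by an Azumaya algebra.
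\end{corollary}

\begin{proof}
The stabilisers act faithfully on a generating sheaf, so its frame bundle is an algebraic space. The second assertion follows from Lemma~\ref{lem:twists}(1).

On a smooth variety every class in $H^2_{\text{\rm\'et}}(X,\Gm)$ is torsion, so it comes from a $\mu_r$-gerbe. This gerbe is a smooth separated Deligne-Mumford stack with coarse moduli space $X$. The part of weight one of a generating sheaf is a twisted vector bundle of positive rank. Its endomorphism algebra represents the given class; see \cite[Thm.~3.6]{EHKV}.
\end{proof}

\section{Mori dream stacks and quotient stacks}

We can now prove the second part of the Main Theorem.

\begin{theorem}\label{thm:presentation}
Let $\kk$ have characteristic $0$. Let $\XX$ be a smooth separated Deligne-Mumford stack whose coarse moduli space $X$ is a scheme and an \MD-space. Then there is a normal affine variety $W$ with an action of $\SL_n\times H_\XX$ such that $\kk[W]^{\SL_n}=\RR(\XX)$ as graded rings and
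\[
\XX=[(W\setminus V(\Jirr))/(\SL_n\times H_\XX)].
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:equiv}, $\XX$ is an \MD-stack. By Theorem~\ref{thm:generating}, it has a generating sheaf $\GG$. The bundle $\GG\oplus(\det\GG)^{-1}$ defines an $\SL_n$-torsor. Let $\widehat W$ be its fibre product with $\widehat\XX$ over $\XX$. This is a smooth algebraic space with $\XX=[\widehat W/(\SL_n\times H_\XX)]$. Its ring of functions $A$ satisfies $A^{\SL_n}=\RR(\XX)$.

The set of connected components of $\widehat W$ is a homogeneous space $H_\XX/H'$. Every character of this group gives a homogeneous unit of $\RR(\XX)$ of the corresponding degree. A line bundle with a nowhere vanishing section is trivial, so this degree is $0$. Hence $\widehat W$ is connected and $A$ is a normal domain.

Choose homogeneous generators $f_1,\dots,f_m$ of $\Jirr$ such that each $\XX_{f_i}$ has an affine coarse moduli space. By (F1) these open substacks cover $\XX$. By Proposition~\ref{prop:adequate}(2), $\widehat W_{f_i}$ is an affine variety, with coordinate ring $A_{f_i}$.

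Every element of $A$ lies in a finite-dimensional representation of $\SL_n\times H_\XX$. So there is a finitely generated invariant subalgebra $B\subset A$ which contains $\RR(\XX)$ and satisfies $B_{f_i}=A_{f_i}$ for all $i$. Its normalisation is contained in $A$ and has the same properties, so we may assume that $B$ is normal. Put $W=\Spec B$. Then $B^{\SL_n}=\RR(\XX)$, and $\widehat W\to W$ is an isomorphism onto $\bigcup W_{f_i}=W\setminus V(\Jirr)$.
\end{proof}

\begin{remark}
Conversely, the existence of such a $W$ makes $\RR(\XX)$ finitely generated, by Hilbert's finiteness theorem. For $n>1$ the closed set $V(\Jirr)\subset W$ may contain divisors, and we do not know whether this can always be avoided.
\end{remark}

It remains to say when the factor $\SL_n$ is not needed. Here the characteristic and the stabilisers are again arbitrary. For separated Deligne-Mumford stacks in characteristic $0$, the description by roots is that of \cite{HM1,HM2,HMT}.

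\begin{theorem}\label{thm:roots}
Let $\XX$ be an \MD-stack with $\Pic(\XX)=\Rf(\XX)$, and let $Y$ be a divisorial model. The following are equivalent:
\begin{enumerate}
\item $\XX$ is an \MD-quotient stack;
\item $\XX$ is an open substack of a stack obtained by roots from $\cC(Y)$;
\item $\XX$ is the quotient of a quasi-affine scheme by a torus.
\end{enumerate}
Suppose that $\XX$ has an adequate moduli space $X$ which is a variety and satisfies the hypotheses of Lemma~\ref{lem:criterion}. Then these conditions are also equivalent to:
\begin{enumerate}
\item[(4)] $\XX$ is obtained by roots from $[(\Spec\RR(X)\setminus V(\Jirr))/H_X]$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$. By Theorem~\ref{thm:cox} and Section~\ref{sec:roots}, roots of type (a) along the $D_i$ and $m$ products with $[\AA^1/\Gm]$ lead from $\cC(Y)$ to $[\Spec\RR(\XX)/\mathsf D(\Cl(\XX))]$. We pass from $\Cl(\XX)$ to $\Rf(\XX)$ by adjoining finitely many elements, one at a time. Each step is a root of type (b) or a product with $\BB\Gm$, according as the new element has finite or infinite order modulo the previous group. So $\cC(\XX)$ is obtained by roots from $\cC(Y)$.

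$(2)\Rightarrow(3)$. Condition (3) asks for a quasi-affine morphism to some $\BB\Gm^N$. The stack $\cC(Y)$ has one, given by an embedding of $H_Y$ into a torus. Each morphism $\cY'\to\cY$ of type (a), (b) or (c) factors through an affine morphism $\cY'\to\cY\times\BB\Gm^n$. Hence the condition is preserved by roots, and also by passing to open substacks.

$(3)\Rightarrow(1)$. Write $\XX=[Z/\Gm^N]$ with $Z$ quasi-affine. The torsor $Z\to\XX$ is given by line bundles, which become trivial on $\widehat\XX$. So there is a morphism $\widehat\XX\to Z$ over $\XX$. It is affine, as both sides are affine over $\XX$. Thus $\widehat\XX$ is a quasi-affine scheme, and it is open in the spectrum of its ring of functions $\RR(\XX)$.

Now take $Y=X$. Clearly (4) implies (2). For $(1)\Rightarrow(4)$, let $f\in\RR(X)$ be homogeneous with $X_f$ affine. Such sets cover $X$. The inclusion $\pi^{-1}(X_f)\subset\XX$ is affine, so its complement has pure codimension one. The components of this complement are the $\DD$ for which $f$ vanishes on $q(\DD)$. Hence $\pi^{-1}(X_f)=\XX_f$. By Proposition~\ref{prop:adequate}, the map $\widehat\XX_f\to\Spec\RR(\XX)_f$ is surjective. So the image of the open immersion $c$ is exactly the preimage of $[(\Spec\RR(X)\setminus V(\Jirr))/H_X]$ under the sequence of roots $\cC(\XX)\to\cC(X)$.
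\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} D.~Abramovich, A.~Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem{Alper} J.~Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014).

\bibitem{Baeker} H.~B\"aker, \emph{Good quotients of Mori dream spaces}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{BM} L.~Braun, J.~Moraga, \emph{Iteration of Cox rings of klt singularities}, arXiv:2103.13524.

\bibitem{EHKV} D.~Edidin, B.~Hassett, A.~Kresch, A.~Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001).

\bibitem{FJ} G.~Frey, M.~Jarden, \emph{Approximation theory and the rank of abelian varieties over large algebraic fields}, Proc. London Math. Soc. 28 (1974).

\bibitem{HS} J.~Hausen, H.~S\"u\ss, \emph{The Cox ring of an algebraic variety with torus action}, Adv. Math. 225 (2010).

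\bibitem{HM1} A.~Hochenegger, E.~Martinengo, \emph{Mori dream stacks}, arXiv:1403.7984.

\bibitem{HM2} A.~Hochenegger, E.~Martinengo, \emph{Maps of Mori dream spaces}, arXiv:1605.06789.

\bibitem{HMT} A.~Hochenegger, E.~Martinengo, F.~Tonini, \emph{Cox rings of algebraic stacks}, arXiv:2004.01445.

\bibitem{HK} Y.~Hu, S.~Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem{deJong} A.~J.~de Jong, \emph{A result of Gabber}, preprint.

\bibitem{KM} S.~Keel, S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).

\bibitem{Kresch} A.~Kresch, \emph{On the geometry of Deligne-Mumford stacks}, Proc. Sympos. Pure Math. 80, Part 1 (2009).

\bibitem{KV} A.~Kresch, A.~Vistoli, \emph{On coverings of Deligne-Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem{LMB} G.~Laumon, L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer (2000).

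\bibitem{Mathur} S.~Mathur, \emph{Experiments on the Brauer map in high codimension}, Algebra Number Theory 16 (2022).

\bibitem{OS} M.~Olsson, J.~Starr, \emph{Quot functors for Deligne-Mumford stacks}, Comm. Algebra 31 (2003).

\bibitem{TT} R.~W.~Thomason, T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser (1990).

\bibitem{Totaro} B.~Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. 577 (2004).

\bibitem{Vezier} A.~Vezier, \emph{Equivariant Cox ring}, arXiv:2009.08675.

\bibitem{Wlodarczyk} J.~W\l odarczyk, \emph{Functorial resolution by torus actions}, arXiv:2203.03090.

\end{thebibliography}

\end{document}
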